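\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\mr{{\mathbb R}}
\def\mn{{\mathbb N}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\del{\delta}
\def\la{\lambda}
\def\ka{\kappa}
\def\at{{\mathfrak a}}
\def\mcg{{\mathcal G}}
\def\mck{{\mathcal K}}
\def\mcl{{\mathcal L}}
\def\mcm{{\mathcal M}}
\def\mcn{{\mathcal N}}
\def\mcp{{\mathcal P}}
\def\mcr{{\mathcal R}}
\def\mcu{{\mathcal U}}
\def\mcv{{\mathcal V}}
\def\sx{{\mathsf x}}
\def\sy{{\mathsf y}}
\def\Id{\operatorname{Id}}

\begin{document}
\title[Singularities of Quasilinear Waves]{Singularities of Quasilinear Conormal Waves after Arbitrary Interactions and Caustics}
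\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quasilinear hyperbolic systems with characteristics of constant multiplicity, such as the compressible Euler equations and the Einstein equations in harmonic coordinates. The Cauchy data are conormal to finitely many $C^\infty$ submanifolds in arbitrary position, and the solution has a fixed finite number of derivatives. We show that, whatever interactions and caustics occur, the solution is within $\del$ of a piecewise polynomial with $O(\del^{-\eps})$ semialgebraic pieces, for every $\eps>0$. This property defines an algebra of functions which is preserved by the nonlinear flow. It follows that the solution has Taylor expansions of all orders outside a set of Hausdorff codimension one, and that its singularities in phase space have at most the dimension of a Lagrangian submanifold.
\end{abstract}
\maketitle

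\section{Introduction}

This paper is about the singularities of solutions $u(t,x)\in\mr^r$, $(t,x)\in[0,T]\times\mr^n$, of quasilinear systems
\begin{equation}\label{sys}
\p_tu+\sum_{j=1}^nA_j(t,x,u)\p_{x_j}u=F(t,x,u),\qquad u(0,x)=u_0(x),
\end{equation}
where $A_j$ and $F$ are real and $C^\infty$ on $\mr^{1+n}\times\mcu$, and $\mcu\subset\mr^r$ is open. The system is assumed to be hyperbolic with characteristics of constant multiplicity:
\begin{equation}\label{hyp}
\sum_{j=1}^n\xi_jA_j(t,x,u)=\sum_{l=1}^L\tau_l(t,x,u,\xi)\,\Pi_l(t,x,u,\xi),\qquad \tau_1<\dots<\tau_L,\quad \xi\neq0 .
\end{equation}
The eigenvalues $\tau_l$ and the spectral projections $\Pi_l$ are $C^\infty$. We suppose that the $\tau_l$ are bounded, with all their derivatives, when $|\xi|=1$ and $u$ stays in a compact subset of $\mcu$. A solution of class $C^s_b$, $s\in\mn$, is one which takes values in a compact subset of $\mcu$ and has bounded continuous derivatives up to order $s$.

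We call $f$ a bounded conormal function with respect to a closed $C^\infty$ submanifold $\Sigma\subset\mr^n$ if $V_1\cdots V_Nf\in L^\infty_{\rm loc}$ for all $N\geq0$ and all $C^\infty$ vector fields $V_j$ tangent to $\Sigma$. Examples are the conormal distributions of sufficiently negative order \cite[Section 18.2]{Hor} and the functions with a jump across a hypersurface. Our data are of the form
\begin{equation}\label{data}
u_0(x)=\Phi(x,f_1(x),\dots,f_J(x)),\qquad\Phi\in C^\infty,
\end{equation}
where $f_j$ is a real bounded conormal function with respect to $\Sigma_j$. Nothing is assumed about the relative position of the $\Sigma_j$.

Bony \cite{Bony1} proved that the singularities of a nonlinear wave propagate as in the linear theory up to about twice its a priori regularity, and M. Beals \cite{Beals} showed that weaker singularities can fill a solid light cone. Conormal data are expected to behave better, with singularities which remain of codimension one. For semilinear equations this has been established one configuration at a time. One and two waves were treated by Bony \cite{Bony2}. Three waves produce a new one, as shown by Rauch and Reed \cite{RauRee}, and it lies on a light cone by the theorem of Melrose and Ritter \cite{MelRit} and Bony \cite{Bony3}. S\'a Barreto and Wang \cite{SaBWan} and S\'a Barreto \cite{SaB} computed its principal symbol and found that it is present unless a degeneracy occurs. Cusps and swallowtails were studied by Melrose \cite{Mel}, Delort \cite{Delort}, Joshi and S\'a Barreto \cite{JosSab} and others.

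The new waves go on to interact and to form caustics of their own, and the resulting family of hypersurfaces need not be locally finite \cite{SaBMel}. So the problem in the large cannot be settled by a finite list of configurations. The closest general result is due to Lebeau \cite{Leb1,Leb2}. For the semilinear wave equation with constant coefficients, and data which are classical conormal to a real analytic hypersurface, he showed that each Sobolev wave front set of the solution lies in a subanalytic isotropic set. His proof expands the solution in multilinear diagrams and depends on analyticity.

Much less is known for quasilinear equations, whose characteristics depend on the solution and inherit its singularities. Alinhac \cite{Ali1,Ali2} treated one wave and two transversal waves, and Chemin \cite{Chemin} data which are singular at one point. For the much stronger impulsive waves of general relativity, Luk and Rodnianski \cite{LukRod} treated two waves. Luk and Van de Moortel \cite{LukVdM} treated three under a symmetry assumption, with limited regularity away from the fronts, and they point out that even very weak triple interactions had been studied only for semilinear equations.

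Our main result makes no assumption on the geometry of the waves. We state it here for the data \eqref{data}; a more general version is Theorem \ref{main1}. For a compactly supported function $f$ on $\mr^m$, we denote its FBI transform by
\begin{equation}\label{fbi}
T_\la f(z,\zeta)=\int e^{-i\la y\cdot\zeta-\la|y-z|^2/2}f(y)\,dy,\qquad(z,\zeta)\in\mr^{2m}.
\end{equation}
A box is a product of compact intervals.

\begin{theorem}\label{main}
There is an integer $s_0=s_0(n,r)$ with the following property. Let $u$ be a solution of \eqref{sys} of class $C^s_b$ on $[0,T]\times\mr^n$, $s\geq s_0$, with $u_0$ of the form \eqref{data}. Let $\Omega=(0,T)\times\mr^n$ and $\chi\in C_0^\infty(\Omega)$.
\begin{enumerate}[1.]
\item For every box $Q\subset[0,T]\times\mr^n$ and every $\eps>0$ there are $k$ and $C$ such that the following holds for all $\del\in(0,1)$. One can divide $Q$ into at most $C\del^{-\eps}$ sets, each defined by at most $k$ polynomial inequalities of degree at most $k$, so that $u$ is within $\del$ in $L^1(Q)$ of a function which is a polynomial of degree at most $k$ on each set.
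\item There is a set $Z\subset\Omega$ of Hausdorff dimension at most $n$ such that, for every $z\in\Omega\setminus Z$ and every $N$, there is a polynomial $P$ with $u(z')=P(z')+O(|z'-z|^N)$.
\item $\chi u$ belongs to the Besov space $B^\gamma_{p,p}(\mr^{n+1})$ for all $p\in(0,\infty)$ and $\gamma<s+\frac1p$.
\item For $(z,\zeta)$ outside a subset of $\mr^{2(n+1)}$ of Hausdorff dimension at most $n+1$, one has $T_{2^j}(\chi u)(z,\zeta)=O(2^{-jN})$ as $j\to\infty$, for every $N$.
\end{enumerate}
\end{theorem}

A single linear plane wave shows that none of the numbers $n$, $s+\frac1p$ and $n+1$ can be improved. The theorem applies to the compressible Euler equations and to systems of quasilinear wave equations, see Remark \ref{examples}. Statement 3 gives regularity of arbitrarily high order in $L^p$ with $p$ small, a phenomenon discovered by DeVore and Lucier \cite{DeVLuc} for scalar conservation laws in one dimension.

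The theorem has limitations. It bounds the size of the singular set, but does not locate it. The exceptional sets are not asserted to be closed, so it says nothing about the size of the singular support, and it does not contain Lebeau's theorem. The number $s_0$ given by the proof is large, and solutions with shocks are not covered.

We call a function tame if it has the property in statement 1. The other statements follow from tameness, and the main work is to show that tameness propagates. We measure functions by the $\ell^p$ norm of their coefficients in an expansion in semialgebraic atoms, and we let $p\to0$. There are three steps:
\begin{enumerate}[(i)]
\item A fixed number of derivatives can be traded for an increase of $1/p$ by one (Proposition \ref{embed}).
\item Composition loses a number of derivatives which does not depend on $p$ (Proposition \ref{comp}). As a consequence, the same is true of the bicharacteristic flow and of geometric optics (Section \ref{optics}). This is what allows the characteristics to depend on $u$.
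\item At each fixed $p$, the equation gains more derivatives than are spent in (i) and (ii) (Lemma \ref{gain}).
\end{enumerate}

Several ideas are borrowed. Measuring a function by the cost of its semialgebraic approximation is due to Yomdin \cite{Yomdin}, and the use of $\ell^p$, $p<1$, is standard in nonlinear approximation \cite{DeVore}. Step (ii) rests on the cutting lemma of computational geometry \cite{Clarkson,HauWel,CEGS}. Step (iii) follows Bony's linearization \cite{Bony1}, with coefficients truncated at a lower frequency as in \cite{Smith,BahChe}. The proof of statement 4 uses Bernstein's dimension count \cite{Bernstein}.

\section{Spaces of Tame Functions}

All functions are Borel measurable. Complex and vector valued functions are treated by components.

\subsection{Semialgebraic Sets}
A subset of $\mr^m$ has complexity at most $k$ if it is a Boolean combination of at most $k$ sets $\{P>0\}$, with $P$ a real polynomial of degree at most $k$. No bound is imposed on the coefficients. The complexity of a function is that of its graph. By the Tarski--Seidenberg theorem \cite{BCR}, a set defined by a first order formula of bounded length from sets of bounded complexity has bounded complexity.

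We say that $S$ cuts $E$ if both $E\cap S$ and $E\setminus S$ are nonempty. Throughout the paper,
\[
\ka(m)=2^{m+1}.
\]
The next lemma is known, with better exponents \cite{CEGS}. We recall the proof because it is essential that the exponents do not depend on $k$.

\begin{lemma}\label{cut}
Given $m$ and $k$, there are $k'$ and $C$ such that the following holds for any sets $S_1,\dots,S_M\subset\mr^m$ of complexity at most $k$.
\begin{enumerate}[(a)]
\item There is a partition of $\mr^m$ into at most $CM^{\ka(m)/2}$ cells of complexity at most $k'$, none of which is cut by any $S_i$.
\item If the $S_i$ have nonnegative weights with sum one, and $R\geq2$, there is a partition into at most $CR^{\ka(m)}$ cells of complexity at most $k'$ such that the $S_i$ which cut any given cell have total weight at most $1/R$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (a), with the exponent $2^m-1$, by induction from $m=0$. The fiber of $S_i$ over $z'\in\mr^{m-1}$ has boundedly many boundary points. Listed in increasing order, these give in all $O(M)$ partially defined functions of $z'$ of bounded complexity. There are $O(M^2)$ subsets of $\mr^{m-1}$ of bounded complexity which record where these functions are defined, how any two of them are ordered, and which boundary points and complementary intervals belong to $S_i$. We apply the inductive hypothesis to these sets. Over each cell, the graphs and the bands which they delimit form $O(M)$ new cells, each described by its base and at most two of the functions.

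For (b), let $E$ range over all sets of complexity at most $k'$. The relation ``$S$ cuts $E$'' is semialgebraic of bounded complexity in the coefficients defining $S$ and $E$. Hence the sets $\{i: S_i\text{ cuts }E\}$ form a family of bounded Vapnik--Chervonenkis dimension. By the $\eps$-net theorem, there is a set of $O(R\log R)$ indices which meets every member of this family of weight at least $1/R$; see \cite{HauWel} and \cite[Chapter 10]{Mat} for both facts. We apply (a) to the $S_i$ with these indices.
\end{proof}

A function on a box $Q$ is a piecewise polynomial of type $(k,M)$ if $Q$ can be partitioned into at most $M$ sets of complexity at most $k$, on each of which the function is a polynomial of degree at most $k$.

\begin{definition}\label{deftame}
A locally bounded function $f$ is tame if, for every box $Q$ in its domain and every $\eps>0$, there are $k$ and $C$ such that for all $\del\in(0,1)$ there is a piecewise polynomial $g$ of type $(k,C\del^{-\eps})$ with $\|f-g\|_{L^1(Q)}\leq\del$.
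\end{definition}

Setting $g=0$ where $|g|>2\sup_Q|f|$ does not increase the error. So, after increasing $k$ and $C$, we may always assume that
\begin{equation}\label{trunc}
|g|\leq2\sup_Q|f|.
\end{equation}

\begin{lemma}\label{semialg}
The functions $f:Q\to[-1,1]$ of complexity at most $k_0$ are tame, with $k$ and $C$ depending only on $Q$, $k_0$ and $\eps$.
\end{lemma}
\begin{proof}
In this proof a short list is a list of $O(\del^{-\eps})$ polynomials, where $\eps>0$ can be taken arbitrarily small and the degrees are bounded independently of $\del$. We may assume that $\del$ is small.

We claim that, for $b$ in a bounded subset of $\mathbb C^D$, there is a short list of polynomials $Y$ in $(\Re b,\Im b)$ such that each root of $y^D+b_1y^{D-1}+\dots+b_D$ is within $\del$ of some $Y(b)$. This is clear if $D=1$, and we use induction on $D$. Translating $y$ by $b_1/D$, we reduce to $b_1=0$. Let $\varrho=\max|b_j|^{1/j}$. The roots have modulus at most $2\varrho$, so $Y=0$ serves when $\varrho\leq\del/2$. Otherwise one of $O(|\log\del|)$ dyadic dilations of $y$ brings $b$ into the compact set $\{b_1=0,\ \frac12\leq\varrho\leq1\}$.

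On this set the roots are not all equal. By the inverse function theorem, near each of its points the polynomial is a product of two monic factors of lower degree, with coefficients holomorphic in $b$. Taylor polynomials on a grid of mesh $\del^\eps$ give a short list which approximates these coefficients within $c\del^D$. If $c$ is small, each root of a factor is within $\del/2$ of a root of the approximate factor. The inductive hypothesis, applied to the approximate factors, proves the claim.

Since the graph of $f$ has empty interior, there is a nonzero polynomial $G$ of bounded degree $D$ with $G(z,f(z))=0$. We normalize it so that $\max_{Q\times[2,3]}|G|=1$, and let the maximum be attained at a point with last coordinate $y_0$. Write $G(z,y_0+y)=\sum q_j(z)y^j$. The $q_j$ are bounded on $Q$ and $\max_Q|q_0|=1$. The function $h=q_0/(f-y_0)$ satisfies
\[
h^D+\sum_{j=1}^Dq_jq_0^{j-1}h^{D-j}=0 .
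\]
By the claim there is a short list of polynomials in $z$, one of which is within $\del^{2D+2}$ of $h$ at each point.

By the Remez inequality \cite{BruGan}, $\{z\in Q:|q_0|<\del^D\}$ has measure $O(\del)$. Outside this set $\del^D/4\leq|h|\leq1$ and $f=y_0+q_0/h$. On $\del^D/8\leq|y|\leq2$, the Taylor polynomials of $1/y$ on intervals of length about $\del^\eps|y|$ form a short list which approximates $1/y$ within $\del$. Composing, we get a short list of polynomials $P_i$ such that the sets $\{|f-P_i|\leq C\del\}$ cover $Q$ up to measure $O(\del)$. These sets have bounded complexity, and we apply Lemma \ref{cut}(a) to them. We put $g=P_i$ on a cell contained in the $i$-th set, for one such $i$, and $g=0$ on the remaining cells. Then $\|f-g\|_{L^1(Q)}=O(\del)$.
\end{proof}

\subsection{Atomic Estimates}
From now on functions may depend on a large parameter $\la$, and on further parameters in which all estimates are uniform. The letters $B,K,\mu,\nu$ denote numbers which may also depend on the parameters and which lie between $\la^{-C}$ and $\la^C$ for some $C$. We always take $K,\mu,\nu\geq1$. An object is fixed if it does not depend on the parameters. The symbol $O(\cdot)$ refers to estimates which are uniform on compact sets, for large $\la$.

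A $k$-atom on a box $Q$ is a function $\at=1_SP$, where $S\subset Q$ has complexity at most $k$, $P$ is a real polynomial of degree at most $k$, and $|P|\leq1$ on $S$.

\begin{definition}\label{defprec}
Let $0<p\leq1$. We write $f\preceq_pB$ on $Q$ if for every $\eps>0$ and $N$ there is $k$ such that, for all large $\la$, there is a finite linear combination $\sum c_i\at_i$ of $k$-atoms with
\[
\sup_Q|f|\leq\la^\eps B,\qquad\|c\|_{\ell^p}\leq\la^\eps B,\qquad\Big\|f-\sum c_i\at_i\Big\|_{L^1(Q)}\leq\la^{-N}.
\]
If no box is specified, this is required on every box in the domain of $f$. We omit $p$ when it does not change.
\end{definition}

Constants and powers of $\log\la$ can be absorbed in $B$, and $f\preceq_pB$ implies $f\preceq_{p'}B$ for $p\leq p'\leq1$. To prove that $f\preceq B$ on $Q$, it suffices to find, for each $\eps$ and $N$, a function $g\preceq\la^\eps B$ with $f-g=O(\la^{-N})$ on $Q$. We use this without further comment.

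\begin{prop}\label{basic}\
\begin{enumerate}[(a)]
\item If $f\preceq B$ and $g\preceq B'$, then $fg\preceq BB'$. A sum of $M\leq\la^C$ functions which are uniformly $\preceq_pB$ is $\preceq_pM^{1/p}B$.
\item If $f$ is a function of $m$ variables and $\p^\alpha f=O(B\nu^{|\alpha|})$ for all $\alpha$, then $f\preceq_pB\nu^{m/p}$.
\item If $\Psi$ is a fixed Schwartz function, then $\Psi(\nu z)\preceq1$.
\item If $f(z,w)\preceq B$ on $Q\times Q'$, then $\int_{Q'}f(z,w)\,dw\preceq B$ on $Q$.
\item Let $G\preceq B$ and $\nabla G=O(\la^C)$ on an open set $\Omega'\subset\mr^{m'}$. Let $E\subset Q$ have bounded complexity, and let $P$ be a polynomial map of bounded degree which sends $E$ into a fixed compact subset of $\Omega'$. Then $1_E\,G\circ P\preceq B$ on $Q$. In particular the estimate for $G$ can be restricted to affine subspaces.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The product of two $k$-atoms is a $2k$-atom, and $\|(c_ic'_j)\|_{\ell^p}=\|c\|_{\ell^p}\|c'\|_{\ell^p}$. The errors remain negligible because all the functions involved are $O(\la^C)$. For sums we use that $\|c\|_{\ell^p}^p$ is additive.

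(b) Divide $Q$ into $O((\la^\eps\nu)^m)$ boxes of side about $(\la^\eps\nu)^{-1}$. On each of them the Taylor polynomial of degree $k$ is $O(B)$ and the error is $O(B\la^{-k\eps})$. For (c), only the $O(\la^{2m\eps})$ boxes which meet $\{|z|\leq\la^\eps/\nu\}$ are needed.

(d) We may assume that $w$ is one variable. The fibers of $S$ consist of boundedly many points and intervals, so $\int1_SP\,dw$ is a bounded function of bounded complexity. By Lemma \ref{semialg} and \eqref{trunc}, it is within $\la^{-N}$ in $L^1$ of a combination of $O(\la^\eps)$ atoms with bounded coefficients, for any $\eps$ and $N$. We apply this to each atom in an approximation of $f$.

(e) Approximate $G$ by $\sum c_i\at_i$, with error $e$, on a finite union of boxes which contains a neighborhood of the compact set. The average of $\int_E|e(P(z)+w)|\,dz$ over $|w|\leq\varrho$ is $O(\varrho^{-m'}\|e\|_{L^1})$. We take $\varrho=\la^{-N-C}$, then an approximation for which this average is $O(\la^{-N})$, and then a $w$ for which the integral is at most its average. The functions $1_E\,\at_i(P(z)+w)$ are atoms, and $G(P(z)+w)-G(P(z))=O(\la^{-N})$ on $E$.
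\end{proof}

If $|c_1|\geq|c_2|\geq\cdots$, then $|c_i|\leq M^{-1/p}\|c\|_{\ell^p}$ for $i>M$, which gives Stechkin's inequality
\begin{equation}\label{stech}
\sum_{i>M}|c_i|\leq M^{1-1/p}\|c\|_{\ell^p}.
\end{equation}

\begin{prop}\label{allp}
If $f=O(B)$, and $f\preceq_p\la^{C}$ for all $p$ with $C$ independent of $p$, then $f\preceq_pB$ for all $p$. A fixed locally bounded function is tame if and only if $f\preceq_p1$ for all $p$.
\end{prop}
\begin{proof}
Given $\eps$ and $N$, we use \eqref{stech} with $M=\lceil\la^\eps\rceil$ and $p$ small. It shows that $f$ is within $2\la^{-N}$ in $L^1(Q)$ of a combination of $M$ atoms. By Lemma \ref{cut}(a), this is a piecewise polynomial of type $(k',O(\la^{\eps\ka(m)}))$. After the truncation \eqref{trunc}, such a piecewise polynomial is a combination of $O(\la^{\eps\ka(m)})$ atoms with coefficients $O(B)$. Since $\eps$ and $N$ are arbitrary, both assertions follow.
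\end{proof}

\subsection{An Embedding Theorem}
We use mollifiers
\[
J_\nu f(z)=\int f(z-w/\nu)\rho(w)\,dw,\qquad\rho\in C_0^\infty,\quad\int\rho=1,
\]
where the moments of $\rho$ of positive order vanish up to a finite order, as high as the argument requires. They may act in only some of the variables, and $\nu$ is taken large enough for $J_\nu f$ to be defined near the box in question.

We call $f$ $\nu$-regular if $\p^\alpha f=O(\la^C\nu^{|\alpha|})$ for all $\alpha$, with $C$ independent of $\alpha$. In this case Taylor's formula shows that, given $\eps$, $N$ and $\alpha$, we can choose $\rho$ so that
\begin{equation}\label{repro}
\p^\alpha f=\p^\alpha J_{\nu'}f+O(\la^{-N}),\qquad\nu'=\la^\eps\nu .
\end{equation}

\begin{lemma}\label{moll} Let $f$ be defined on an open set.
\begin{enumerate}[(a)]
\item If $f\preceq B$, then $\p^\alpha J_\nu f\preceq B\nu^{|\alpha|}$.
\item If $f\in C^j$ and $\p^\alpha f\preceq B$ for $|\alpha|=j$, then $f-J_\nu f\preceq B\nu^{-j}$.
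\item If $f\preceq B$ and $f$ is $\nu$-regular, then $\p^\alpha f\preceq B\nu^{|\alpha|}$ for all $\alpha$.
\end{enumerate}
In (a) and (b), the derivatives are taken in the variables in which $J_\nu$ acts.
\end{lemma}
\begin{proof}
If $f\preceq B$, then $f(z-\vartheta w/\nu)\preceq B$, both for $\vartheta=1$ and as a function of $(z,w,\vartheta)$ with $0\leq\vartheta\leq1$. Indeed atoms pull back to atoms, and translations preserve the $L^1$ norm. So (a) follows from Proposition \ref{basic}(a), (b) and (d), with the derivatives placed on $\rho$. Part (b) follows in the same way from Taylor's formula with integral remainder. Part (c) follows from (a) and \eqref{repro}.
\end{proof}

\begin{prop}\label{embed}
Let $f$ be of class $C^{2m}$ on an open subset of $\mr^m$.
\begin{enumerate}[(a)]
\item If $\p^\alpha f=O(1)$ for $|\alpha|\leq2m$, then $f\preceq_11$.
\item If $\p^\alpha f\preceq_pB$ for $|\alpha|\leq2m$, then $f\preceq_qB$, where $\frac1q=\frac1p+1$.
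\end{enumerate}
\end{prop}
\begin{proof}
Fix $Q$, $\eps$ and $N$, and let $f_\nu=J_{2\nu}f-J_\nu f$. Then
\[
f=J_{\nu_0}f+\sum_\nu f_\nu+O(\la^{-N}),
\]
where $\nu_0$ is fixed and $\nu$ runs over $O(\log\la)$ dyadic numbers. The first term is handled by Proposition \ref{basic}(b), so it is enough to estimate each $f_\nu$. In case (a), $\p^\alpha f_\nu=O(\nu^{|\alpha|-2m})$ and Proposition \ref{basic}(b) applies again.

In case (b), $f_\nu$ is $\nu$-regular, and $f_\nu\preceq_pB\nu^{-2m}$ by Lemma \ref{moll}(b). Let $\nu'=\la^\eps\nu$ and $B'=\la^\eps B\nu^{-2m}$. We use \eqref{repro} and approximate $f_\nu$ accurately enough in $L^1$ on a slightly larger box. This gives
\[
f_\nu=J_{\nu'}\Big(\sum c_i\at_i\Big)+O(\la^{-N})\ \text{ on }Q,\qquad\|c\|_{\ell^p}\leq B',\quad|c_1|\geq|c_2|\geq\cdots .
\]
Let $M=\lceil\nu'^{2m}\rceil$, let $g_1$ be the sum of the first $M$ terms, and let $g_2$ be the sum of the others. By H\"older's inequality the coefficients of $g_1$ have $\ell^q$ norm at most $M^{1/q-1/p}B'$, so $J_{\nu'}g_1\preceq_qMB'$. By \eqref{stech}, $|g_2|\leq M^{1-1/p}B'$, and Proposition \ref{basic}(b) gives
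\[
J_{\nu'}g_2\preceq_qM^{1-1/p}\nu'^{m/q}B'\leq MB',
\]
because $1/q\leq2/p$. Since $MB'\leq2\la^{(2m+1)\eps}B$, the proposition follows.
\end{proof}

\subsection{Composition}
In the following estimate, the exponent $\ka(m)$ does not depend on $p$.

\begin{prop}\label{comp}
Let $Q\subset\mr^m$ be a box, and let $\phi$ map $Q$ into a fixed compact subset of an open set $\Omega'\subset\mr^{m'}$. Suppose that $\phi\preceq K$ on $Q$, and that $G\in C^\infty(\Omega')$ satisfies $\p^\alpha G\preceq B\nu^{|\alpha|}$ for all $\alpha$. Then
\[
G\circ\phi\preceq B(K\nu)^{\ka(m)}\quad\text{on }Q.
\]
In particular, if $G$ is a fixed $C^\infty$ function and $\phi\preceq1$, then $G\circ\phi\preceq1$.
\end{prop}
\begin{proof}
The bound on the supremum is clear. Fix $\eps$ and $N$, and choose $\tilde\phi=\sum c_i\at_i$, $\at_i=1_{S_i}P_i$, $c_i\in\mr^{m'}$, with
\[
\|c\|_{\ell^p}\leq\la^\eps K,\qquad\|\phi-\tilde\phi\|_{L^1(Q)}\leq\la^{-N'},
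\]
where $N'$ is large. We apply Lemma \ref{cut}(b) with weights proportional to $|c_i|^p$ and $R=(\la^{2\eps}K\nu)^p$. This divides $Q$ into $O(R^{\ka(m)})$ cells $E$ of bounded complexity. On a cell $E$, the terms for which $S_i$ does not cut $E$ add up to a single polynomial map $P_E$ of bounded degree. So
\[
\tilde\phi=P_E+\psi_E\ \text{ on }E,\qquad\psi_E=\sum_{S_i\text{ cuts }E}c_i1_E\at_i .
\]
The coefficients of $\psi_E$ have $\ell^p$ norm at most $R^{-1/p}\la^\eps K=\la^{-\eps}\nu^{-1}$. Hence $|\psi_E|\leq\la^{-\eps}\nu^{-1}$ and $\psi_E\preceq\nu^{-1}$.

Let $X\subset\Omega'$ be a fixed finite union of boxes whose interior contains the compact set in the statement. We replace each $E$ by $E\cap P_E^{-1}(X)$. On the discarded set $|\phi-\tilde\phi|$ is bounded below, so this set has measure $O(\la^{-N'})$. On a fixed compact neighborhood of $X$, the function $G$ and its Lipschitz constant are $O(\la^C)$. If $N'$ is large, $G\circ\phi$ is therefore within $\la^{-N}$ in $L^1(Q)$ of $\sum_E1_E\,G\circ\tilde\phi$. By Taylor's formula,
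\[
1_E\,G\circ\tilde\phi=\sum_{|\alpha|<j}\frac1{\alpha!}\,1_E\,(\p^\alpha G)(P_E)\,\psi_E^\alpha+O(B\la^{1-j\eps})1_E,
\]
and the remainder is $O(\la^{-N})$ for large $j$. By Proposition \ref{basic}(e) and (a), each term of the sum is $\preceq B$, uniformly in $E$. Adding over the cells costs a factor
\[
R^{\ka(m)/p}=(\la^{2\eps}K\nu)^{\ka(m)} .
\]
Since $\eps$ and $N$ are arbitrary, the proof is complete.
\end{proof}

\begin{prop}\label{conormal}
A $C^\infty$ function of finitely many tame functions is tame, and bounded conormal functions are tame. In particular the data \eqref{data} are tame.
\end{prop}
\begin{proof}
The first assertion follows from Propositions \ref{allp} and \ref{comp}. For the second, we may subdivide the box and assume that $f=g\circ\Theta$, where $\Theta$ is a diffeomorphism which takes $\Sigma$ to $\{y'=0\}$, $y=(y',y'')$, and $g$ is compactly supported with
\[
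|\p_{y'}^\alpha\p_{y''}^\beta g|\leq C_{\alpha\beta}|y'|^{-|\alpha|}.
\]
Let $\chi\in C_0^\infty$ be equal to one near $0$, let $\nu$ be a dyadic number comparable to $\la^N$, and put $g_\nu=(1-\chi(\nu y'))g$. This function is $\nu$-regular. It is a sum of $O(\log\la)$ functions $G_j(2^jy',y'')$, with $G_j$ in a bounded subset of $C_0^\infty$. Linear changes of variables preserve atoms, so Proposition \ref{basic}(b) gives $g_\nu\preceq_p1$ for all $p$.

By Lemma \ref{moll}(c) and Proposition \ref{comp}, $g_\nu\circ\Theta\preceq_p\nu^{\ka(n)}$ for all $p$. As this function is bounded, it is $\preceq_p1$ for all $p$ by Proposition \ref{allp}. Finally $\|f-g_\nu\circ\Theta\|_{L^1}=O(\la^{-N})$, and $N$ is arbitrary.
\end{proof}

\section{Geometric Optics with Atomic Estimates}\label{optics}

In this section $1/p$ is a positive integer.

\subsection{Flows of Vector Fields}
Let $b(t,z)$ be a time dependent vector field on $\mr^d$, supported in a fixed compact subset of $\mr^{1+d}$. We denote by $X(t,t',z)$ the position at time $t$ of the trajectory which is at $z$ at time $t'$. The variational equations and Gronwall's inequality show that $X$ is locally bounded in $C^j$ if $b$ is bounded in $C^j$, $j\geq1$. In the same way, by induction on $|\alpha|$, if $b=O(1)$ then
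\begin{equation}\label{flowreg}
\p^\alpha b=O(\nu^{|\alpha|-1})\text{ for all }\alpha\neq0\quad\Longrightarrow\quad\p^\alpha X=O(\nu^{|\alpha|-1})\text{ for all }\alpha\neq0 .
\end{equation}

\begin{prop}\label{flow}
Let $\sigma_0(d)=\ka(d+3)+2d+5$. If $b$ is bounded in $C^{\sigma_0(d)}$ and $\p^\alpha b\preceq_p1$ for $|\alpha|\leq\sigma_0(d)$, then $X\preceq_p1$.
\end{prop}
\begin{proof}
Write $\sigma_0=\sigma_0(d)$, and let $X_\nu$ be the flow of $b_\nu=J_\nu b$. Then $X-X_\nu=O(1/\nu)$, and $X_\nu$ is $\nu$-regular by \eqref{flowreg}. So it suffices to fix $N$ and to prove, for $j=1,\dots,1/p$, that
\begin{equation}\label{flowind}
X_\nu\preceq_{1/j}1\quad\text{uniformly for dyadic }\nu\leq\la^N .
\end{equation}
For $j=1$ this follows from Proposition \ref{embed}(a). Suppose that it holds for some $j<1/p$, and let $2\nu\leq\la^N$. Differentiating $X_\nu(t,t'',X_{2\nu}(t'',t',z))$ in $t''$, we obtain the Alekseev--Gr\"obner formula
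\begin{gather*}
(X_{2\nu}-X_\nu)(t,t',z)=\int_{t'}^tG\big(t,t'',X_{2\nu}(t'',t',z)\big)\,dt'',\\
G(t,t'',z)=\p_zX_\nu(t,t'',z)\,(b_{2\nu}-b_\nu)(t'',z).
\end{gather*}
The hypothesis on $b$ also holds with $1/j$ in place of $p$. By Lemma \ref{moll} and \eqref{flowind}, we get $\p^\alpha G\preceq_{1/j}\nu^{1-\sigma_0+|\alpha|}$ for all $\alpha$. We apply Proposition \ref{comp} in the $d+3$ variables $(t,t',t'',z)$, and then integrate; the limits of integration are described by atoms. The result is
\[
X_{2\nu}-X_\nu\preceq_{1/j}\nu^{1-\sigma_0+\ka(d+3)}=\nu^{-2(d+2)} .
\]
By Lemma \ref{moll}(c) and Proposition \ref{embed}(b), $X_{2\nu}-X_\nu\preceq_{1/(j+1)}1$. There are $O(\log\la)$ such differences, and $X_1$ is bounded in $C^\infty$. So \eqref{flowind} holds for $j+1$.
\end{proof}

\subsection{Phases and Amplitudes}
Let $d=2n+n^2+r^2$ and let $\sigma\geq\sigma_0(d)+2$ be an integer. Let $I$ be an open interval, and let $U\in C_b^\sigma(I\times\mr^n)$ be a fixed function, with values in a compact set $\mcu_0\subset\mcu$, such that
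\begin{equation}\label{Hp}
\p^\alpha U\preceq_p1,\qquad|\alpha|\leq\sigma .
\end{equation}
Let $\mu=\la^\theta$, where $0<\theta\leq\frac12$ is fixed, and let $v=J_\mu U$. The mollifier acts in $(t,x)$ and does not depend on $p$. For large $\la$, $v$ is defined over any given compact subinterval of $I$, which is all we need. By Lemma \ref{moll},
\begin{equation}\label{vest}
\p^\alpha v\preceq1,\qquad\p^\alpha(U-v)\preceq\mu^{|\alpha|-\sigma},\qquad|\alpha|\leq\sigma .
\end{equation}
Also $\p^\alpha v=O(1+\mu^{|\alpha|-\sigma})$ for all $\alpha$.

We write \eqref{sys} as $\mcn(u)=0$. The linearization of $\mcn$ at $v$, and the negative of its transpose, are
\[
\mcp w=\p_tw+\sum A_j\p_{x_j}w+A_0w,\qquad\mcl W=\p_tW+\sum\p_{x_j}(A_j^TW)-A_0^TW .
\]
Here $A_j=A_j(t,x,v)$, and $A_0$ is a fixed $C^\infty$ function of $(t,x,v,\p_xv)$.

We write $f\in\mcg^b$ if $f\preceq_p\mu^b$ and $f$ is $\mu$-regular. Then $\mcg^b\cdot\mcg^{b'}\subset\mcg^{b+b'}$, and derivatives map $\mcg^b$ to $\mcg^{b+1}$ by Lemma \ref{moll}(c). The construction which follows is that of Lax \cite{Lax}. We need to estimate it in these classes.

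\begin{prop}\label{wkb}
There is a constant $c=c(n)\geq1$ with the following property. Suppose that the length of $I$ is less than a positive number which depends on the system, $\mcu_0$, the mollifier and $\|U\|_{C^2}$, but not on $p$. Let $\chi\in C_0^\infty(\mr^n)$. Then there are real functions $\phi_l$ and $r\times r$ matrices $a_{l,j}$, $1\leq l\leq L$, $j\geq0$, of the variables $(t,x,t_0,\xi)\in I\times\mr^n\times I\times(\mr^n\setminus0)$, such that:
\begin{enumerate}[(a)]
\item $\phi_l$ and $a_{l,j}$ are positively homogeneous in $\xi$ of degrees $1$ and $-j$, and $a_{l,j}$ vanishes for $x$ outside a fixed compact set.
\item $\phi_l\in\mcg^c$ and $a_{l,j}\in\mcg^{c(j+1)}$. Moreover $|\p_x\phi_l|\geq|\xi|/2$ and $\p^\alpha\p_x\phi_l=O(\mu^{|\alpha|})$.
\item For every $N$, the sum $W_N=\sum_l\sum_{j\leq N}i^je^{-i\phi_l}a_{l,j}$ satisfies
\[
W_N|_{t=t_0}=\chi(x)e^{-ix\cdot\xi}\Id,\qquad\mcl W_N=i^N\sum_le^{-i\phi_l}\mcl a_{l,N}.
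\]
\end{enumerate}
\end{prop}
\begin{proof}
We first recall the construction, and omit the index $l$ when possible. Let $h(t,x,\eta)=\tau_l(t,x,v(t,x),\eta)$, and let $(\sx,\eta)(t,y,t_0,\xi)$ solve
\begin{equation}\label{ham}
\dot\sx=h_\eta,\quad\dot\eta=-h_x,\qquad(\sx,\eta)|_{t=t_0}=(y,\xi).
\end{equation}
Since $v$ is bounded in $C^2$, for short $I$ we have $|\p_y\sx-\Id|\leq\frac12$ everywhere. So $y\mapsto\sx$ has an inverse $\sy(t,x,t_0,\xi)$. As $h$ is homogeneous of degree one, $\phi=\sy\cdot\xi$ solves
\[
\p_t\phi+h(t,x,\p_x\phi)=0,\qquad\phi|_{t=t_0}=x\cdot\xi .
\]
Along the rays $\p_x\phi=\eta$, and $|\p_x\phi|\geq|\xi|/2$.

With all symbols evaluated at $(t,x,v,\p_x\phi)$, put
\begin{gather*}
\pi=\Pi_l^T,\qquad\mcm=\sum_{l'\neq l}(\tau_{l'}-\tau_l)\Pi_{l'}^T,\qquad\mcm^\sharp=\sum_{l'\neq l}(\tau_{l'}-\tau_l)^{-1}\Pi_{l'}^T,\\
V=\p_t+h_\eta\cdot\p_x,\qquad\Gamma=\pi\,(\mcl\pi)-V\pi .
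\end{gather*}
Then $\mcl(e^{-i\phi}a)=e^{-i\phi}(-i\mcm a+\mcl a)$. Differentiating $(\sum\xi_jA_j-\tau_l)\Pi_l=0$ in $\xi_j$ gives $\pi A_j^T\pi=h_{\eta_j}\pi$. It follows that $\pi\mcl g=Vg+\Gamma g$ whenever $g=\pi g$. On the other hand, if $Vg+\Gamma g$ is in the range of $\pi$, then $V((\Id-\pi)g)=-(V\pi)(\Id-\pi)g$, so $g=\pi g$ provided this holds at $t=t_0$.

We define $a_j=g_j+e_j$ by $e_0=0$ and
\begin{equation}\label{transp}
Vg_j+\Gamma g_j=-\pi\mcl e_j,\qquad e_{j+1}=-\mcm^\sharp\mcl a_j,
\end{equation}
with the following values at $t=t_0$:
\[
g_{l,0}=\chi\pi_l,\qquad g_{l,j}=-\pi_l\sum_{l'}e_{l',j},\quad j\geq1 .
\]
Then $\pi\mcl a_j=0$, $\mcm a_0=0$ and $\mcm a_{j+1}+\mcl a_j=0$. Since $\sum\pi_l=\Id$ at $t=t_0$, we obtain (c), and (a) is clear.

Let $Z(t,y,t_0,\xi)$ solve $\dot Z=-\Gamma Z$ along the rays, with $Z=\Id$ at $t=t_0$. In the coordinates $(t,y,t_0,\xi)$, the solution of $Vg+\Gamma g=f$ is
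\begin{equation}\label{duh}
g(t)=Z(t)\Big(g(t_0)+\int_{t_0}^tZ(t')^{-1}f(t')\,dt'\Big).
\end{equation}

We now prove (b). The Hessian $H=\p_x^2\phi=\p_y\eta\,(\p_y\sx)^{-1}$ is $O(1)$. Along the rays it solves the Riccati equation
\[
\dot H=-h_{xx}-h_{x\eta}H-Hh_{\eta x}-Hh_{\eta\eta}H,\qquad H|_{t=t_0}=0 .
\]
Since $\p_t\p_x\phi=-h_x-Hh_\eta$, the matrix $\Gamma$ is a fixed $C^\infty$ function of $(t,x,\eta,H,v,\p v)$. Thus $(\sx,\eta,H,Z)$ solves a system of ordinary differential equations in $\mr^d$. Its right side is a fixed $C^\infty$ function of $t$, the unknowns, and the derivatives of $v$ of order at most two.

When $(t,y,t_0,\xi)$ stays in a compact set, the trajectories stay in a fixed compact set on which $\eta\neq0$ and $Z$ is invertible. So we may multiply the right side by a fixed cutoff function. By \eqref{vest} and Proposition \ref{comp}, the resulting vector field satisfies the hypotheses of Proposition \ref{flow}. It also satisfies that of \eqref{flowreg}, with $\nu=\mu$. We restrict its flow to the initial values $H=0$, $Z=\Id$ by Proposition \ref{basic}(e), and treat $Z^{-1}$ by Proposition \ref{comp}. This gives
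\begin{equation}\label{rays}
\sx,\ \eta,\ Z,\ Z^{-1}\in\mcg^0,\qquad\p^\alpha(\sx,\eta)=O(\mu^{|\alpha|-1}),\quad\alpha\neq0 .
\end{equation}

Next we estimate the inverse map. Implicit differentiation gives $\p^\alpha\sy=O(\mu^{|\alpha|-1})$ for $\alpha\neq0$, and hence $\p^\alpha\p_x\phi=O(\mu^{|\alpha|})$. Let $\nu=\la^\eps\mu$ and $\rho_\nu(x)=\nu^n\rho(\nu x)$. By \eqref{repro} and a change of variables,
\[
\sy(t,x,t_0,\xi)=\int\rho_\nu\big(x-\sx(t,y,t_0,\xi)\big)\,y\,\det\p_y\sx(t,y,t_0,\xi)\,dy+O(\la^{-N}).
\]
For $x$ in a box, $y$ may be restricted to a fixed box. We have $\p^\alpha\rho_\nu\preceq\nu^{n+|\alpha|}$ by Proposition \ref{basic}(c), and $\det\p_y\sx\preceq\mu^n$. So Proposition \ref{comp} shows that $\sy\in\mcg^{c_1}$, where $c_1=2n+\ka(3n+2)$.

By Proposition \ref{comp} and the chain rule, passing from the coordinates $(t,x,t_0,\xi)$ to $(t,y,t_0,\xi)$, or back, maps $\mcg^b$ into $\mcg^{b+c_2}$, where $c_2=(c_1+1)\ka(3n+2)$. In particular $\phi$ and $\p_x\phi$ belong to $\mcg^{c_2}$. By the same proposition, $\pi$, $\mcm^\sharp$ and the coefficients of $\mcl$ belong to $\mcg^{c_3}$, where $c_3=c_2\ka(3n+2)$.

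By \eqref{transp} and \eqref{duh}, the $a_{l,j+1}$ are obtained from the $a_{l,j}$ as finite sums of terms, each produced by boundedly many operations of the following kinds: a first derivative, multiplication by $Z^{\pm1}$ or by an element of $\mcg^{c_3}$, one of the two changes of coordinates, restriction to $t=t_0$, and integration from $t_0$ to $t$. The bound on their number is an absolute constant, and each of them maps $\mcg^b$ into $\mcg^{b+c_3}$. The $a_{l,0}$ are obtained from $\chi$ in the same way. This proves (b), with $c$ an absolute multiple of $c_3$.
\end{proof}

\section{The Propagation of Tameness}

We fix the constants in the following order. With $c$ as in Proposition \ref{wkb}, let
\[
\theta=\frac1{2c},\qquad\ell=n+1+2\ka(3n+2).
\]
Choose an integer $\sigma$, and define $s_0$, by
\begin{equation}\label{const}
\sigma\geq\sigma_0(2n+n^2+r^2)+2,\qquad\theta(\sigma-1)\geq\ell+2n+4,\qquad s_0=\sigma+\ell+2n+3 .
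\end{equation}
These numbers depend only on $n$ and $r$. The general form of our result is the following.

\begin{theorem}\label{main1}
Let $u$ be a solution of \eqref{sys} of class $C^{s_0}_b$ on $[0,T]\times\mr^n$. If $u_0$ is tame, then $u$ is tame on $[0,T]\times\mr^n$, and $u(t,\cdot)$ is tame for every $t\in[0,T]$.
\end{theorem}
\begin{proof}
Write $s=s_0$. It suffices to prove the theorem on $[0,T_0]$ for all $T_0$ less than a positive number which depends only on the system, the range of $u$ and $\|u\|_{C^2}$. We can then start again from $t=T_0$ and reach $T$ in finitely many steps.

We extend $u|_{[0,T_0]\times\mr^n}$ to a function $U\in C^s_b(I\times\mr^n)$, where $I$ is an open interval slightly larger than $[0,T_0]$. For $t<0$ we put
\[
U(t,x)=\sum_{i=1}^{s+1}\gamma_iu(-it,x),\qquad\text{where }\sum_i\gamma_i(-i)^j=1\text{ for }0\leq j\leq s,
\]
and we do likewise at $t=T_0$. We take $I$ so close to $[0,T_0]$ that $U$ has values in a fixed compact neighborhood $\mcu_0\subset\mcu$ of the closure of the range of $u$. Since $\|U\|_{C^2}\leq C_s\|u\|_{C^2}$, we can choose the bound on $T_0$ so that $I$ is as short as Proposition \ref{wkb} requires. Affine changes of variables preserve atoms, so estimates $\p^\alpha u\preceq_p1$ on $[0,T_0]\times\mr^n$ carry over to $U$.

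\begin{lemma}\label{gain}
Let $1/p\in\mn$. If $U$ satisfies \eqref{Hp}, then $\p^\alpha U\preceq_p1$ for $|\alpha|\leq\sigma+2n+2$.
\end{lemma}
\begin{proof}
Let $\mu=\la^\theta$, $v=J_\mu U$, $w=U-v$ and $\nu=\la^{1-1/s}$. Note that $\mu\leq\nu$. We define $\mcr=\mcn(U)-\mcn(v)-\mcp w$, so that
\begin{equation}\label{lin}
\mcp w=-\mcn(v)-\mcr\quad\text{on }[0,T_0]\times\mr^n .
\end{equation}
By Taylor's formula, $\mcr$ is a quadratic form in $(w,\p_xw)$ whose coefficients are fixed $C^\infty$ functions of $(t,x,v,\p_xv,w,\p_xw)$. Let $|\alpha|=\sigma-1$. Each term of $\p_x^\alpha\mcr$ involves derivatives of $v$ and $w$ of order at most $\sigma$, and contains two factors $\p_x^{\alpha'}w$ and $\p_x^{\alpha''}w$ with $|\alpha'|+|\alpha''|\leq\sigma+1$. So \eqref{vest} and Proposition \ref{comp} give $\p_x^\alpha\mcr\preceq\mu^{1-\sigma}$. By Lemma \ref{moll}(b), with $J_\nu$ acting in $x$,
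\begin{equation}\label{f1}
f_1=\mcr-J_\nu\mcr\preceq\mu^{1-\sigma}\nu^{1-\sigma}\leq\la^{2-\sigma-\theta(\sigma-1)} .
\end{equation}
Since $u_0$ is tame, $u_0-J_\nu u_0\preceq_q1$ for every $q$. This function is also $O(\nu^{-s})$, so by Proposition \ref{allp}
\begin{equation}\label{f0}
f_0=u_0-J_\nu u_0\preceq\nu^{-s}=\la^{1-s}.
\end{equation}
In view of \eqref{const}, both $f_0$ and $f_1$ are $\preceq\la^{-\ell-\sigma-2n-2}$.

Next we express the high frequencies of $u$ in terms of $f_0$ and $f_1$. Let $\chi\in C_0^\infty(\mr^n)$, let $W_N$ be given by Proposition \ref{wkb}, and let $\widehat f$ denote the Fourier transform in $x$. For $t_0\in[0,T_0]$, integration by parts gives
\begin{equation}\label{dual}
\widehat{\chi w}(t_0,\xi)=\int W_N^Tw\,\big|_{t=0}\,dx+\int_0^{t_0}\!\!\int\big(W_N^T\mcp w+(\mcl W_N)^Tw\big)\,dx\,dt .
\end{equation}
Let $\xi/\la$ stay in a compact subset of $\mr^n\setminus0$. By homogeneity, and since $\mu^c=\la^{1/2}$, we have $\mcl W_N=O(\la^{2-N/2})$. Moreover $\int W_N^Tf\,dx=O(\la^{-\infty})$ whenever $\p_x^\alpha f=O(\nu^{|\alpha|})$ for all $\alpha$. Indeed, by Proposition \ref{wkb}(b), each integration by parts against the phase gains a factor $\nu/\la=\la^{-1/s}$. This applies to $f=v$, $\mcn(v)$, $J_\nu u_0$ and $J_\nu\mcr$. So \eqref{lin} and \eqref{dual} give
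\begin{equation}\label{repr}
\widehat{\chi u}(t_0,\xi)=\int W_N^T|_{t=0}\,f_0\,dx-\int_0^{t_0}\!\!\int W_N^Tf_1\,dx\,dt+O(\la^{2-N/2}).
\end{equation}

The oscillatory factors in $W_N$ have no good atomic estimates, but they disappear on integration in $|\xi|$. Choose $\beta_0\in C_0^\infty(\mr^n\setminus0)$ with $\sum_{j\in\mathbb Z}\beta_0(2^{-j}\xi)=1$ for $\xi\neq0$, and $\gamma\in C_0^\infty((1,2))$ with $\int\gamma(\varrho)\,d\varrho/\varrho=1$. The function
\[
\beta(\xi)=\int\beta_0(\xi/\varrho)\gamma(\varrho)\,\frac{d\varrho}\varrho
\]
also defines a dyadic partition of unity. Let $\Delta_\la=\beta(D_x/\la)$, and fix $\alpha$ with $|\alpha|\leq\sigma+2n+2$. By \eqref{repr},
\begin{equation}\label{repr2}
\p_x^\alpha\Delta_\la(\chi u)(t_0,x_0)=\int\mck|_{t=0}\,f_0\,dx-\int_0^{t_0}\!\!\int\mck f_1\,dx\,dt+O(\la^{n+|\alpha|+2-N/2}),
\end{equation}
where
\[
\mck(t_0,x_0,t,x)=(2\pi)^{-n}\int e^{ix_0\cdot\xi}(i\xi)^\alpha\beta(\xi/\la)W_N^T(t,x,t_0,\xi)\,d\xi .
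\]
We insert the definition of $\beta$ and set $\xi=\la\varrho\omega$. By homogeneity,
\[
\mck=(2\pi)^{-n}\sum_l\sum_{j\leq N}i^{j+|\alpha|}\la^{n+|\alpha|-j}\int\Psi_j\big(\la(x_0\cdot\omega-\phi_l)\big)\,\omega^\alpha\beta_0(\omega)\,a_{l,j}^T\,d\omega .
\]
Here $\phi_l$ and $a_{l,j}$ are evaluated at $(t,x,t_0,\omega)$, and
\[
\Psi_j(\vartheta)=\int e^{i\varrho\vartheta}\varrho^{n+|\alpha|-j-1}\gamma(\varrho)\,d\varrho
\]
is a fixed Schwartz function.

We have $x_0\cdot\omega-\phi_l\preceq\la$. By Proposition \ref{basic}(c), and Proposition \ref{comp} in the $3n+2$ variables $(t_0,x_0,t,x,\omega)$, it follows that
\[
\Psi_j\big(\la(x_0\cdot\omega-\phi_l)\big)\preceq\la^{2\ka(3n+2)} .
\]
Also $\la^{-j}a_{l,j}\preceq\la^{1/2}$. Therefore $\mck\preceq\la^{\ell+|\alpha|}$ for every $N$, and the same holds for $\mck|_{t=0}$ by Proposition \ref{basic}(e). We combine this with \eqref{f1}, \eqref{f0} and \eqref{repr2}. Since $N$ is arbitrary,
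\begin{equation}\label{piece}
\p_x^\alpha\Delta_\la(\chi u)\preceq\la^{|\alpha|-\sigma-2n-2}\leq1\quad\text{on }[0,T_0]\times\mr^n .
\end{equation}

It remains to add up the frequencies. Let $\psi=1-\sum_{j\geq1}\beta(2^{-j}\,\cdot)\in C_0^\infty(\mr^n)$. Given $\eps\in(0,1)$, let $\la_1$ and $\la_2$ be dyadic numbers comparable to $\la^\eps$ and $\la^{1/\eps}$. Since $|\alpha|<s$,
\[
\p_x^\alpha(\chi u)=\p_x^\alpha\psi(D_x/\la_1)(\chi u)+\sum_{\la_1<\la'\leq\la_2}\p_x^\alpha\Delta_{\la'}(\chi u)+O(\la^{-1/\eps}),
\]
where $\la'$ is dyadic. The first term is $\preceq\la_1^{n+|\alpha|}$, by \eqref{Hp} and Proposition \ref{basic}(a), (c) and (d). The sum has $O(\log\la)$ terms. Each is $\preceq1$ with respect to the parameter $\la'$, by \eqref{piece}. It is then also $\preceq1$ with respect to $\la$, because $\la'$ lies between two fixed positive powers of $\la$. As $\eps$ and $\chi$ are arbitrary, we conclude that $\p_x^\alpha u\preceq1$ on $[0,T_0]\times\mr^n$ for $|\alpha|\leq\sigma+2n+2$.

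Finally, the equation expresses each space-time derivative of $u$ of order at most $\sigma+2n+2$ as a fixed $C^\infty$ function of $(t,x)$ and of these spatial derivatives. The lemma now follows from Proposition \ref{comp}.
\end{proof}

We return to the theorem. By Proposition \ref{embed}(a), \eqref{Hp} holds for $p=1$. If it holds for $p=1/j$, then Lemma \ref{gain} and Proposition \ref{embed}(b), with $m=n+1$, show that it holds for $p=1/(j+1)$. Neither $\sigma$ nor $I$ changes in this step. Hence $U\preceq_p1$ for all $p$. By Proposition \ref{basic}(e), also $u(t,\cdot)\preceq_p1$ for all $p$ and all $t\in[0,T_0]$. Proposition \ref{allp} shows that these functions are tame.
\end{proof}

\section{The Singularities of Tame Functions}

In this section $f$ is a fixed compactly supported tame function on $\mr^m$. We approximate it on a box containing its support, and extend the approximations by zero.

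\subsection{The Singular Set}
\begin{prop}\label{sing}
Suppose that $f\in C^s$, $s\geq1$. Then $f$ has Taylor expansions of all orders at every point outside a set of Hausdorff dimension at most $m-1$. Moreover $f\in B^\gamma_{p,p}(\mr^m)$ for $0<p<\infty$ and $\gamma<s+1/p$.
\end{prop}
\begin{proof}
Fix an integer $N\geq2$ and $\eps>0$. For dyadic $h<1$, choose a piecewise polynomial $g$ of type $(k,Ch^{-\eps})$ with $\|f-g\|_{L^1}\leq h^{(m+1)N+m}$. Let $Y_h$ be the union of the zero sets of the nonzero polynomials which define its pieces. The $h$-neighborhood of a hypersurface of bounded degree has volume $O(h)$ in a fixed ball \cite{Wongkew}. So, for fixed $R$, the part of the $Rh$-neighborhood of $Y_h$ which lies in a fixed ball can be covered by $O(h^{1-m-\eps})$ balls of radius $h$.

On a ball of radius $Rh$ which does not meet $Y_h$, the function $g$ is a polynomial $P$ of degree at most $k$. We claim that
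\begin{equation}\label{locpoly}
|f-P|\leq Ch^N\quad\text{on this ball}.
\end{equation}
Indeed, the mean of $|P|$ over the ball is bounded. By the equivalence of norms on polynomials, $|P|\leq C$ and $|\nabla(f-P)|\leq C/h$ there. If $\eta$ is the supremum of $|f-P|$ on the ball, it follows that $\|f-g\|_{L^1}\geq\eta(\eta h)^m/C$, and this gives \eqref{locpoly}.

Let $Z_{N,\eps}$ be the set of points which are within $h$ of $Y_h$ for infinitely many $h$. By the covering estimate, its Hausdorff dimension is at most $m-1+\eps$. If $z\notin Z_{N,\eps}$, then for all small dyadic $h$ there is a polynomial $P_h$ of degree at most $k$ with $|f-P_h|\leq Ch^N$ on the ball of radius $h$ about $z$. Hence
\[
|\p^\alpha(P_h-P_{h/2})(z)|\leq Ch^{N-|\alpha|}.
\]
For $|\alpha|<N$ the numbers $\p^\alpha P_h(z)$ converge, with error $O(h^{N-|\alpha|})$. For $|\alpha|\geq N$ they are $O(h^{N-|\alpha|}|\log h|)$. So there is a polynomial $P$ with $f(z')=P(z')+O(|z'-z|^{N-1})$. The set of points at which no such polynomial exists lies in $Z_{N,\eps}$ for every $\eps$, and so has dimension at most $m-1$. The union over $N$ gives the first assertion.

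For the second, take $N>\gamma$ and $\eps<1+(s-\gamma)p$. We use compactly supported wavelets $\psi$, sufficiently smooth and with more than $\max(k,s)$ vanishing moments. By \cite[Theorem 3.5]{Triebel}, it suffices to show that the coefficients $d_{h,i}=h^{-m}\int f(z)\psi(z/h-i)\,dz$ satisfy
\[
\sum_hh^{m-\gamma p}\sum_{i\in\mathbb Z^m}|d_{h,i}|^p<\infty .
\]
At each scale $O(h^{-m})$ of them are nonzero, and they are all $O(h^s)$. By \eqref{locpoly}, all but $O(h^{1-m-\eps})$ of them are $O(h^N)$. So the sum is at most $C\sum_h(h^{1-\eps+(s-\gamma)p}+h^{(N-\gamma)p})$, which is finite.
\end{proof}

\subsection{The Singularities in Phase Space}
\begin{lemma}\label{holo}
Let $\at$ be a $k$-atom on a box in $\mr^m$, and let $D\geq1$. The span $\mcv_D$ of the distributions $\p^\beta(y^\alpha\at)$, $|\alpha|,|\beta|\leq D$, has dimension at most $CD^m$, where $C=C(k,m)$.
\end{lemma}
\begin{proof}
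We follow \cite{Bernstein}. Let $\at=1_SP$, and let $G$ be the product of the nonzero polynomials which define $S$. Then $1_S$ is locally constant on $\{G\neq0\}$. Put $\at_\varsigma=|G|^\varsigma\at$. If $\Re\varsigma>D$, then $\at_\varsigma\in C^D$, and each $\p^\beta(y^\alpha\at_\varsigma)$ is the product of $G^{-D}|G|^\varsigma1_S$ and a polynomial of degree $O(D)$. So these functions span a space of dimension at most $CD^m$.

This says that, on pairing them with any test functions, all minors of size greater than $CD^m$ vanish. The minors are holomorphic in $\Re\varsigma>0$, so they vanish there too. We let $\varsigma\downarrow0$ and use that $\at_\varsigma\to\at$ in $L^1$.
\end{proof}

\begin{prop}\label{phase}
For all $R$, $N$ and $\eps>0$, the set
\[
\{(z,\zeta):\ |(z,\zeta)|\leq R,\ |T_\la f(z,\zeta)|\geq\la^{-N}\}
\]
can be covered by $O(\la^{m/2+\eps})$ balls of radius $\la^{-1/2}$. Consequently, outside a set of Hausdorff dimension at most $m$, one has $T_{2^j}f(z,\zeta)=O(2^{-jN})$ for every $N$.
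\end{prop}
\begin{proof}
By tameness and \eqref{trunc}, $f$ is within $\la^{-N}/2$ in $L^1$ of a combination of $O(\la^\eps)$ $k$-atoms with bounded coefficients. So, after increasing $N$, it suffices to prove the covering estimate uniformly for a $k$-atom $\at$ on a fixed box.

Let $(z_i,\zeta_i)$, $1\leq i\leq M$, be a maximal $\la^{-1/2+\eps}$-separated subset of the set in question for $\at$. Trivially $M=O(\la^m)$. We will show that $M=O(\la^{m/2+m\eps})$, which gives the estimate since $\eps$ is arbitrary. Put
\[
\varphi_i(\zeta)=e^{-\la|\zeta-\zeta_i|^2/2}\,T_\la\at(z_i,\zeta).
\]
We have $|\varphi_i(\zeta_i)|\geq\la^{-N}$ and $\nabla\varphi_i=O(\la)$, so $\|\varphi_i\|_{L^2}\geq\la^{-N'}$ for some fixed $N'$.

For $i\neq j$ we have $\langle\varphi_i,\varphi_j\rangle=O(\la^{-\infty})$. This is clear if $|\zeta_i-\zeta_j|\geq\frac12\la^{-1/2+\eps}$. Otherwise $|z_i-z_j|\geq\frac12\la^{-1/2+\eps}$, and it follows from Plancherel's theorem, because $\varphi_i(\cdot/\la)$ is the Fourier transform of a function bounded by $Ce^{-\la|y-z_i|^2/4}$. The $\varphi_i$ are exponentially small outside the ball $\{|\zeta|\leq R+1\}$, so these estimates also hold in $L^2$ of this ball.

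A one-dimensional Gaussian $e^{-\la(y-z)^2/2}$, $z\in\mr$, is bounded by $e^{1/2}$ in the strip $|\Im y|\leq\la^{-1/2}$. On a fixed interval, its Chebyshev expansion truncated at degree $D$ therefore has error $O(\la^{1/2}e^{-D\la^{-1/2}/C})$. Let $D=\lceil\la^{1/2+\eps}\rceil$. With an error $O(\la^{-\infty})$ on the ball, we can then replace the Gaussian in \eqref{fbi}, and the one in the definition of $\varphi_i$, by polynomials of degree at most $D$. The resulting functions have the form $\widehat{w_i}(\la\zeta)$, with $w_i\in\mcv_D$. For large $\la$ their Gram matrix on the ball is strictly diagonally dominant, so the $w_i$ are linearly independent. Lemma \ref{holo} gives $M\leq CD^m$, as claimed.

For fixed $R$ and $N$, the points which lie in the set of the statement for infinitely many $\la=2^j$ form a set of dimension at most $m+2\eps$, for every $\eps>0$. The union over integers $R$ and $N$ gives the last assertion.
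\end{proof}

We can now prove Theorem \ref{main}. By Proposition \ref{conormal} the data \eqref{data} are tame. By Theorem \ref{main1} the solution $u$ is tame, which is statement 1. Then $\chi u$ is a compactly supported tame function of class $C^s$ on $\mr^{n+1}$. Statements 2, 3 and 4 follow from Propositions \ref{sing} and \ref{phase} with $m=n+1$, where for statement 2 we use a sequence of cutoffs $\chi$ which exhausts $\Omega$. \qed

\begin{remark}\label{examples}
The compressible Euler equations for the density, the velocity $\mathbf v$ and the entropy, with positive density and positive sound speed $c_s$, are symmetrizable. Their eigenvalues are $\mathbf v\cdot\xi$ and $\mathbf v\cdot\xi\pm c_s|\xi|$, so \eqref{hyp} holds.

Consider next a system $\sum g^{\alpha\beta}(\psi,\p\psi)\p_\alpha\p_\beta\psi=f(\psi,\p\psi)$, where $g$ is Lorentzian and the level sets of $t$ are spacelike. The Einstein vacuum equations in harmonic coordinates are of this form. After division by $g^{00}$, the principal symbol is $(\tau+b\cdot\xi)^2-h^{jk}\xi_j\xi_k$, where $h$ is positive definite and repeated indices are summed. With $X=\p_t+b\cdot\p_x$, $\psi_0=\p_t\psi$ and $\psi_j=\p_{x_j}\psi$, we have
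\[
X\psi=\psi_0+b^j\psi_j,\qquad X\psi_j=\p_{x_j}\psi_0+b^k\p_{x_j}\psi_k,\qquad X\psi_0+b^jX\psi_j=h^{jk}\p_{x_j}\psi_k+f/g^{00}.
\]
This can be solved for the time derivatives, and so has the form \eqref{sys}. If we freeze the coefficients and replace $\psi_0$ by $\psi_0+b^j\psi_j$, its principal part consists of a transport equation and the equations of acoustics. It is diagonalizable, with eigenvalues $b\cdot\xi$ and $b\cdot\xi\pm(h^{jk}\xi_j\xi_k)^{1/2}$. So Theorems \ref{main} and \ref{main1} apply to $u=(\psi,\p\psi)$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ali1} S. Alinhac, \emph{\'Evolution d'une onde simple pour des \'equations non-lin\'eaires g\'en\'erales}, Current Topics in Partial Differential Equations, Kinokuniya, Tokyo, 1986, 63--90.
\bibitem{Ali2} S. Alinhac, \emph{Interaction d'ondes simples pour des \'equations compl\`etement non-lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 91--132.
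\bibitem{BahChe} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999), 1337--1377.
\bibitem{Beals} M. Beals, \emph{Self-spreading and strength of singularities for solutions to semilinear wave equations}, Ann. of Math. 118 (1983), 187--214.
\bibitem{Bernstein} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972), 273--285.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{Bony1} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.
\bibitem{Bony2} J.-M. Bony, \emph{Interaction des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, S\'em. Goulaouic--Meyer--Schwartz 1981--82, exp. 2.
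\bibitem{Bony3} J.-M. Bony, \emph{Second microlocalization and propagation of singularities for semilinear hyperbolic equations}, Hyperbolic Equations and Related Topics (Katata/Kyoto, 1984), Academic Press, 1986, 11--49.
\bibitem{BruGan} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.
\bibitem{CEGS} B. Chazelle, H. Edelsbrunner, L. Guibas and M. Sharir, \emph{A singly exponential stratification scheme for real semi-algebraic varieties and its applications}, Theoret. Comput. Sci. 84 (1991), 77--105.
\bibitem{Chemin} J.-Y. Chemin, \emph{R\'egularit\'e de la solution d'un probl\`eme de Cauchy fortement non lin\'eaire \`a donn\'ees singuli\`eres en un point}, Ann. Inst. Fourier 39 (1989), 101--121.
\bibitem{Clarkson} K. Clarkson, \emph{New applications of random sampling in computational geometry}, Discrete Comput. Geom. 2 (1987), 195--222.
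\bibitem{Delort} J.-M. Delort, \emph{Conormalit\'e des ondes semi-lin\'eaires le long des caustiques}, S\'em. \'Equations aux D\'eriv\'ees Partielles, \'Ecole Polytechnique, 1988--89, exp. 15.
\bibitem{DeVore} R. DeVore, \emph{Nonlinear approximation}, Acta Numer. 7 (1998), 51--150.
\bibitem{DeVLuc} R. DeVore and B. Lucier, \emph{High order regularity for conservation laws}, Indiana Univ. Math. J. 39 (1990), 413--430.
\bibitem{HauWel} D. Haussler and E. Welzl, \emph{$\eps$-nets and simplex range queries}, Discrete Comput. Geom. 2 (1987), 127--151.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{JosSab} M. Joshi and A. S\'a Barreto, \emph{The generation of semilinear singularities by a swallowtail caustic}, Amer. J. Math. 120 (1998), 529--550.
\bibitem{Lax} P. Lax, \emph{Asymptotic solutions of oscillatory initial value problems}, Duke Math. J. 24 (1957), 627--646.
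\bibitem{Leb1} G. Lebeau, \emph{Probl\`eme de Cauchy semi-lin\'eaire en 3 dimensions d'espace. Un r\'esultat de finitude}, J. Funct. Anal. 78 (1988), 185--196.
\bibitem{Leb2} G. Lebeau, \emph{\'Equations des ondes semi-lin\'eaires II. Contr\^ole des singularit\'es et caustiques non lin\'eaires}, Invent. Math. 95 (1989), 277--323.
\bibitem{LukRod} J. Luk and I. Rodnianski, \emph{Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations}, Camb. J. Math. 5 (2017), 435--570.
\bibitem{LukVdM} J. Luk and M. Van de Moortel, \emph{Nonlinear interaction of three impulsive gravitational waves I, II}, arXiv:2101.08353 and arXiv:2106.05479.
\bibitem{Mat} J. Matou\v sek, \emph{Lectures on Discrete Geometry}, Springer, 2002.
\bibitem{Mel} R. Melrose, \emph{Semilinear waves with cusp singularities}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles, 1987, exp. 10.
\bibitem{MelRit} R. Melrose and N. Ritter, \emph{Interaction of nonlinear progressing waves for semilinear wave equations}, Ann. of Math. 121 (1985), 187--213.
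\bibitem{RauRee} J. Rauch and M. Reed, \emph{Singularities produced by the nonlinear interaction of three progressing waves; examples}, Comm. Partial Differential Equations 7 (1982), 1117--1133.
\bibitem{SaB} A. S\'a Barreto, \emph{Interactions of semilinear progressing waves in two or more space dimensions}, arXiv:2001.11061.
\bibitem{SaBMel} A. S\'a Barreto and R. Melrose, \emph{Examples of non-discreteness for the interaction geometry of semilinear progressing waves in two space dimensions}, Partial Differential Equations (Rio de Janeiro, 1986), Lecture Notes in Math. 1324, Springer, 1988.
\bibitem{SaBWan} A. S\'a Barreto and Y. Wang, \emph{Singularities generated by the triple interaction of semilinear conormal waves}, arXiv:1809.09253.
\bibitem{Smith} H. Smith, \emph{A parametrix construction for wave equations with $C^{1,1}$ coefficients}, Ann. Inst. Fourier 48 (1998), 797--835.
\bibitem{Triebel} H. Triebel, \emph{Theory of Function Spaces III}, Birkh\"auser, 2006.
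\bibitem{Wongkew} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.
\bibitem{Yomdin} Y. Yomdin, \emph{Semialgebraic complexity of functions}, J. Complexity 21 (2005), 111--148.
\end{thebibliography}
\end{document}
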